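\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\title[Patterson's conjecture over global function fields]{Mixed braid groups, points on the sphere, and Patterson's conjecture over global function fields}
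\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the sum over primes of Gauss sums of order $N$, where $N\ge3$ is a prime power, and of order $2N$ when $N$ is odd. It holds over every global function field whose constant field has odd order and is large in terms of $N$. The main term has the shape $X^{1/2+1/N}/\log X$, as predicted by Patterson for $N=3$. The proof rests on a vanishing range for the twisted homology of mixed braid groups, obtained by exchanging a point of a configuration with the point at infinity, and on a stability theorem for surface braid groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a global function field with constant field $\F_q$, where $q$ is odd. Let $S$ be a finite nonempty set of places whose ring $\cO$ of $S$-integers is a principal ideal domain, and put $K_S=\prod_{v\in S}K_v$. For nonzero $c\in\cO$, write $|c|=\#(\cO/c)=q^{\deg c}$, and let $\Nm_c:\cO/c\to\F_q$ be the norm. Fix a generator $\omega$ of $\Omega^1_{\cO/\F_q}$ and a nontrivial additive character $\psi$ of $\F_q$. The \textit{Gauss sum} attached to a character $\chi$ of $\F_q^\times$ is
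\[
g_\chi(c):=\sum_{d\in(\cO/c)^\times}\chi(\Nm_c d)\,\psi\Big(\sum_{v\in S}\mathrm{Tr}_{\F_v/\F_q}\Res_v\frac{d}{c}\,\omega\Big).
\]
When $c$ is prime, $g_\chi(c)/|c|^{1/2}$ lies on the unit circle.

The distribution of such numbers is a problem going back to Kummer. Over number fields, Heath-Brown and Patterson \cite{HBP,Pat87} proved that Gauss sums of order at least $3$ at prime arguments are equidistributed. Patterson \cite{Pat78} conjectured that cubic Gauss sums nevertheless have a bias of size $X^{5/6}/\log X$ over the primes of norm at most $X$. Over $\mathbb{Q}(\sqrt{-3})$, a smoothed form of this was proved by Dunn and Radziwi{\l}{\l} \cite{DR} under the generalized Riemann hypothesis, and an unconditional proof is given in the preprint \cite{OAI}. David, Dunn, Hamieh and Lin \cite{DDHL} conjectured a bias of size $X^{3/4}/\log X$ in the quartic case. Over $\F_q[t]$, Ma \cite{Ma} bounded the sum over primes of degree $n$ by $O_q(4^nq^{(1/2+1/N)n})$ for the orders considered below. He conjectured that the exponent $1/2+1/N$ is sharp and asked for a leading term.

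We obtain the leading term over function fields of arbitrary genus. For a smooth, geometrically connected affine curve $U/\F_q$ with zeta function $Z_U(u)$, put
\[
C_U:=Z_U(q^{-2})\Big/\lim_{u\to1/q}(1-qu)Z_U(u).
\]
Throughout the paper, $N\ge3$ is a prime power and $\delta:=1/(9N^3)$.

\begin{thm}\label{thm:main}
Let $\chi$ have order $o$, where either $o=N$, or $o=2N$ with $N$ odd. Suppose that $q>2^{18N^3}$. Let $U=\mathrm{Spec}\,\cO$, and let $\Psi$ be any function on the finite group $K_S^\times/K_S^{\times o}$. Then
\[
\sum_{\substack{\pi \bmod \cO^{\times o}\\ \pi\text{ prime},\ \deg\pi=n}}\Psi(\pi)\frac{g_\chi(\pi)}{|\pi|^{1/2}}
=C_U\big(\tau(n)-\theta^n\tau'(n)\big)\frac{q^{(1/2+1/N)n}}{n}+O\big(q^{(1/2+1/N-\delta)n}\big)
\]
as $n\to\infty$. Here $|\theta|=1$, and $\tau,\tau'$ are functions of $n\bmod o$ given by residues of Kubota's Dirichlet series. We have $\tau'=0$ if $o$ is odd, and $\tau=0$ if $o=2N$.
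\end{thm}

The quantities $\tau$, $\tau'$ and $\theta$ are defined in Section~\ref{sec:gauss}. We explain there why the theorem also covers the twisted Gauss sums $g_\chi(r,\pi)$. The condition on $q$ does not depend on the genus of $K$ or on $S$.

Theorem~\ref{thm:main} follows from a comparison between primes and square-free divisors which makes no use of automorphic forms. Let $\Conf_n(U)$ be the space of reduced effective divisors of degree $n$ on $U$. Fix a prime $\ell\nmid q$ and an isomorphism $\overline{\mathbb{Q}}_\ell\cong\C$.

\begin{defn}
A lisse $\overline{\mathbb{Q}}_\ell$-sheaf on $\Conf_n(U)$ is \textit{admissible} if its monodromy group is finite, its geometric monodromy group has order prime to $q$, and inertia along the discriminant divisor of $\Sym^nU$ acts by a scalar character of order $\mathrm{lcm}(2,N)$.
\end{defn}

\begin{thm}\label{thm:compare}
Let $q>2^{18N^3}$ be prime to $2N$, and let $U/\F_q$ be a smooth, geometrically connected affine curve. If $f$ is the trace function of an admissible sheaf $\cL$ on $\Conf_n(U)$, then
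\[
n\sum_{\substack{\fp\text{ prime}\\ \deg\fp=n}}f(\fp)=C_U\sum_{D\in\Conf_n(U)(\F_q)}(1-\mu(D))f(D)+O_{U,N}\big(\rk(\cL)\,q^{(1/2+1/N-\delta)n}\big).
\]
\end{thm}

In words, $f$ has the same bias over primes as over all square-free divisors with an odd number of prime factors. We have not tried to optimize $\delta$ or the bound on $q$. The method does not reach small $q$, nor orders other than those in Theorem~\ref{thm:main}.

\subsection{Outline of the argument}

As in the classical treatment by sums of type I and type II, we detect primes by summing $\mu(E)\deg(E)f(F+E)$ over pairs of divisors of degrees $a=\deg F$ and $b=\deg E$. These sums are governed by the twisted homology of spaces of $a$ blue and $b$ red points. On the plane, Ma's vanishing line \cite{Ma} bounds each of them by roughly the size of the expected main term. We must beat this bound when $a$ and $b$ are both large, and evaluate the sum when one of them is small.

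Section~\ref{sec:braid} deals with the first task on the plane. When $N$ divides the number of points, our local system does not distinguish the point at infinity from the others, so a larger symmetric group acts on its homology. (For constant coefficients this action is classical; see, e.g., \cite{Get}.) On a product of two classes of lowest degree, two overlapping symmetric groups are then forced to commute. This kills almost all such products, and yields a better vanishing line (Theorem~\ref{thm:vanishing}).

Section~\ref{sec:surface} transfers this result to all open surfaces. It also shows that adding a point at a puncture is a homology isomorphism in all but the top few degrees (Proposition~\ref{prop:stab}), which handles the second task. We prove Theorem~\ref{thm:compare} in Section~\ref{sec:primes} and Theorem~\ref{thm:main} in Section~\ref{sec:gauss}.

\section{Twisted homology of mixed braid groups}\label{sec:braid}

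In this section we prove a vanishing range for the mixed braid group $B_{a,b}$, the preimage of $S_a\times S_b$ in $B_{a+b}$. All coefficients are complex. Fix a primitive $N$th root of unity $\zeta$, and let $\kappa$ be the character of $B_n$ sending each standard generator to $-\zeta$.

\subsection{Homology as an Ext algebra}

Let $V$ be a super vector space with a homogeneous basis of size $r$, braided by
\[
v\otimes v'\mapsto-\zeta(-1)^{|v||v'|}v'\otimes v.
\]
Put $H^d_n:=H_{n-d}(B_n;V^{\otimes n})$. In terms of the pure braid group $PB_n$,
\begin{equation}\label{eq:schur}
H^d_n=\big(H_{n-d}(PB_n;\kappa)\otimes V^{\otimes n}\big)_{S_n},
\end{equation}
where $S_n$ permutes the tensor factors with Koszul signs.

Juxtaposition of braids makes $H=\bigoplus H^d_n$ a ring. Counting occurrences of each basis vector refines the degree $n$ to a \textit{weight} $\gamma\in\mathbb{N}^r$, with $|\gamma|=n$. The braid exchanging two blocks of strands acts on a product of weight spaces as a scalar times the flip. Hence homogeneous elements of $H$ commute up to nonzero scalars.

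\begin{thm}[Ellenberg--Tran--Westerland \cite{ETW}]\label{thm:etw}
There is an isomorphism of rings $H\cong\Ext_{\fA}(\C,\C)$ taking $H^d_n$ to the part of $\Ext^d$ of internal degree $n$. Here $\fA$ is the quantum shuffle algebra of $V^*$, with the braiding twisted by a sign.
\end{thm}

The algebra $\fA$ is connected and $\mathbb{N}^r$-graded. The isomorphism is natural in $V$, so it preserves weights. If $V$ is an even line, $\fA$ is a quantum divided power algebra, which by \cite{Cal} is
\begin{equation}\label{eq:gamma}
\Gamma=\C[x]/(x^N)\otimes\C[z],\qquad\deg x=1,\quad\deg z=N.
\end{equation}
If $V$ is an odd line, the same holds with $N$ replaced by the order of $-\zeta$.

The next lemma is a variant, which keeps track of products, of the principle that vanishing in low degrees propagates \cite{ES,Ma}.

\begin{lem}\label{lem:window}
Suppose that $e\ge1$ and that $H^e_n=0$ for $n<w$. Let $X$ be an $\mathbb{N}^r$-graded $\fA$-module with finite-dimensional weight spaces, and let $d\ge1$. Then every weight of
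\[
\Ext^{d+e}_\fA(X,\C)\big/H^e_w\cdot\Ext^d_\fA(X,\C)
\]
has the form $\gamma+\gamma'$, where $\gamma$ is a weight of $\Ext^d_\fA(X,\C)$ and $\gamma'\in\mathbb{N}^r$ has $|\gamma'|>w$.
\end{lem}

\begin{proof}
Let $Q$ be the $e$th syzygy in a minimal free resolution of the right module $\C$. Its space of generators is dual to $H^e$. So $Q$ lives in degrees $\ge w$, and $Q/Q_{>w}$ is the trivial module $(H^e_w)^*$. Since $\Tor_{d+e}(\C,X)=\Tor_d(Q,X)$, there is an exact sequence
\[
\Tor_d(Q_{>w},X)\to\Tor_{d+e}(\C,X)\to(H^e_w)^*\otimes\Tor_d(\C,X).
\]
The second map is dual to the Yoneda product. Filtering $Q_{>w}$ by degree shows that the weights of the first term have the stated form.
\end{proof}

The first assertion below is the vanishing line of \cite{Ma}.

\begin{lem}\label{lem:line}
We have $H^{2j}_n=0$ for $n<jN$ and $H^{2j+1}_n=0$ for $n\le jN$. Moreover, $H^{2j}_{jN}$ is spanned by products of $j$ elements of $H^2_N$.
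\end{lem}

\begin{proof}
The full twist is central in $B_n$ and acts on $V^{\otimes n}$ by $\zeta^{n(n-1)}$. The homology vanishes unless this scalar is $1$. As $N$ is a prime power, this gives $H^*_n=0$ for $2\le n<N$. Hence $H^2_n=0$ for $n<N$, and clearly $H^1_0=0$. Now apply Lemma~\ref{lem:window} repeatedly with $X=\C$, $e=2$ and $w=N$.
\end{proof}

\subsection{Exchanging a point with infinity}

\begin{prop}\label{prop:alt}
The alternating group $A_{2N}$ acts trivially on $H_{2N-4}(PB_{2N};\kappa)$.
\end{prop}

\begin{proof}
For a finite set $I$, let $L$ be the rank-one local system on the ordered configuration space $\PConf_I(\C)$ with monodromy $\zeta^2$ around each diagonal. For $|I|=jN$, put
\[
E_I:=H_{j(N-2)}(\PConf_I(\C);L).
\]
Apply Lemma~\ref{lem:line} to a purely even $V$, in weights whose entries are $0$ or $1$. We find that the homology of $\PConf_I(\C)$ vanishes below degree $j(N-2)$. We also find that $E:=E_{\{1,\dots,2N\}}$ is spanned by the images of the products
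\[
m:E_I\otimes E_J\to E,\qquad I\sqcup J=\{1,\dots,2N\},\quad|I|=|J|=N.
\]

\textit{Step 1: the larger group.} Suppose that $N$ divides $|I|$, and put $I_+=I\sqcup\{\infty\}$. Let $\cM_I$ be the moduli space of distinct points of $\mathbb{P}^1$ labelled by $I_+$, so that $\PConf_I(\C)\cong\cM_I\times\mathrm{Aff}(\C)$. The full twist acts trivially on $L$, so $L$ descends to a local system $L_I$ on $\cM_I$. By the K\"unneth formula, $H_*(\cM_I;L_I)$ vanishes below the degree of $E_I$ and equals $E_I$ in that degree.

When the point $i\in I$ circles the point $\infty$, the monodromy of $L_I$ is $\zeta^{-2(|I|-1)}=\zeta^2$. Thus $L_I$ has monodromy $\zeta^2$ whenever one of the points labelled by $I_+$ circles another. These loops generate $H_1(\cM_I;\mathbb{Z})$, so the isomorphism class of $L_I$ is invariant under the symmetric group $S_{I_+}$. We obtain a projective action of $S_{I_+}$ on $E_I$, extending the given action of $S_I$.

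\textit{Step 2: compatibility with products.} Let $|I|=|J|=N$. We claim that for each $\sigma\in S_{I_+}$, the maps $\sigma\circ m$ and $m\circ(\sigma\otimes1)$ agree up to a nonzero scalar.

Let $Y=\PConf_{I_+}(\C)$, and let $\phi:Y\to\cM_I$ be the map induced by $\C\subset\mathbb{P}^1$. It is the composite of a trivial $\mathrm{Aff}(\C)$-bundle and the map which forgets one marked point. The latter is a bundle of punctured spheres, with trivial monodromy on the homology of the fibre. Since $H_*(\cM_I;L_I)$ vanishes below degree $N-2$, the Serre spectral sequence shows that
\[
\phi_*:H_{N-2}(Y;\phi^*L_I)\to E_I
\]
is an isomorphism. Define $G:Y\times\PConf_J(\C)\to\cM_{I\sqcup J}$ by
\[
G(x,y)=\big((x_i)_{i\in I_+},(1/\epsilon y_j)_{j\in J}\big),\qquad\epsilon^{-1}=(1+\max|x_i|)(1+\max|y_j|).
\]
Both $\phi$ and $G$ are $S_{I_+}$-equivariant. Comparing monodromies gives $G^*L_{I\sqcup J}\cong\phi^*L_I\boxtimes L$.

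The product $m$ is induced by placing a small copy of $y\in\PConf_J(\C)$ at a point $w$ far to the right of $x\in\PConf_I(\C)$. In the coordinate $1/(t-w)$ on $\mathbb{P}^1$, this map is homotopic to $G\circ(\iota\times\mathrm{id})$, where $\iota(x)=((1/(x_i-w))_{i\in I},0)$. Since $\phi\circ\iota$ is the projection to $\cM_I$, we get $m=G_*\circ(\phi_*^{-1}\otimes1)$. This proves the claim. Juxtaposition is homotopy commutative, so the same holds for $S_{J_+}$ acting on the second factor.

\textit{Step 3: conclusion.} By Step 2, the image of $m$ is stable under $S_{I_+}$ and $S_{J_+}$. These groups generate $S_{(I\sqcup J)_+}$, which contains $S_{2N}$. As $S_{2N}$ permutes the decompositions $I\sqcup J$ transitively, $m$ is surjective.

For $i\in I$ and $j\in J$, the transpositions $(i\,\infty)$ and $(j\,\infty)$ act through different tensor factors. Their commutator is a $3$-cycle, and it therefore acts on $E$ as a scalar. The permutations acting as scalars form a normal subgroup, so it contains $A_{2N}$. This group is perfect and acts linearly on $E$, so it acts trivially.
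\end{proof}

\subsection{An improved vanishing range}

From now on $V$ has one even and one odd basis vector. The part of $H^d$ of weight $(a,b)$ is
\[
H^d_{a,b}=H_{a+b-d}(B_{a,b};\kappa\otimes\sgn_b),
\]
where $\sgn_b$ is the sign character of $S_b$. By Proposition~\ref{prop:alt}, $H_{2N-4}(PB_{2N};\kappa)$ is a sum of trivial and sign representations. So \eqref{eq:schur} gives
\begin{equation}\label{eq:mixed}
H^4_{a,b}=0\qquad\text{if }a+b=2N\text{ and }a,b\ge2.
\end{equation}

\begin{thm}\label{thm:vanishing}
If $H^d_{a,b}\ne0$ and $n=a+b$, then
\[
d\le\frac{6\,(3Nn-\min(a,b))}{9N^2-1}+8.
\]
If $N$ is odd, the same holds with $b$ in place of $\min(a,b)$.
\end{thm}

\begin{proof}
By \eqref{eq:gamma}, $H^2_{N,0}$ and $H^2_{0,N}$ are each spanned by one element. Call these $y_1$ and $y_2$, and note that $y_2=0$ if $N$ is odd. By \eqref{eq:mixed} we have $y_1y_2=0$. For the same reason, the product of two homogeneous elements of $H^2_N$ vanishes if neither has weight $(N,0)$ or $(0,N)$. By Lemma~\ref{lem:line}, $H^6_{3N}$ is therefore spanned by the elements $y_1^2u$ and $y_2^2u$, with $u\in H^2_N$ homogeneous. Again by \eqref{eq:mixed}, a nonzero $y_2^2u$ has $a\le1$, and a nonzero $y_1^2u$ has $b\le1$.

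We now use Carlson's device of attaching a module to a cohomology class. Let $X_i$ be the extension of the augmentation ideal $\fA^+$ by a shift of $\C$ which is classified by $y_i\in\Ext^1_\fA(\fA^+,\C)=H^2$. There is a long exact sequence of left $H$-modules
\begin{equation}\label{eq:les}
\cdots\to H^{d-1}\xrightarrow{\cdot y_i}H^{d+1}\to\Ext^d_\fA(X_i,\C)\to H^d\xrightarrow{\cdot y_i}H^{d+2}\to\cdots.
\end{equation}
The map to $H^d$ lowers weights by $(N,0)$ if $i=1$, and by $(0,N)$ if $i=2$. Since $y_i$ is central up to scalars, it kills the kernel and cokernel of $\cdot y_i$. Hence $y_i^2$ kills $\Ext_\fA(X_i,\C)$.

Put $\lambda_1(a,b)=3N(a+b)-a$ and $\lambda_2(a,b)=3N(a+b)-b$. Then $\lambda_1(a,b)\ge9N^2-1$ in each of the following cases: when $a+b>3N$, and when $a+b=3N$ and $a\le1$. The symmetric statement holds for $\lambda_2$. Apply Lemma~\ref{lem:window} with $X=X_i$, $e=6$ and $w=3N$. It shows that for $d\ge1$, the least value of $\lambda_i$ on the weights of $\Ext^d_\fA(X_i,\C)$ grows by at least $9N^2-1$ when $d$ grows by $6$. So every weight $\gamma$ of $\Ext^d_\fA(X_i,\C)$ satisfies
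\begin{equation}\label{eq:slope}
6\lambda_i(\gamma)\ge(9N^2-1)(d-6).
\end{equation}

Let $0\ne h\in H^d_{a,b}$. If $hy_i=0$ for some $i$, then $h$ lifts to $\Ext^d_\fA(X_i,\C)$ by \eqref{eq:les}, and \eqref{eq:slope} gives
\[
6\big(\lambda_i(a,b)+3N^2-N\big)\ge(9N^2-1)(d-6).
\]
For odd $N$ this always applies with $i=2$. Otherwise $hy_1$ is a nonzero element of $H^{d+2}$ killed by $y_2$, and we obtain
\[
6\big(\lambda_2(a,b)+6N^2-N\big)\ge(9N^2-1)(d-4).
\]
Each of these inequalities implies the stated bound.
\end{proof}

\section{Configuration spaces of open surfaces}\label{sec:surface}

In this section $\Sigma$ is a connected, oriented, non-compact surface of finite type, with first Betti number $\beta$. We first extend the bounds of Section~\ref{sec:braid} to $\Sigma$, and then prove a stability theorem.

\begin{defn}
A local system $\cL$ on $\Conf_n(\Sigma)$ has \textit{type $\zeta$} if every positive half twist of two points acts as the scalar $-\zeta$.
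\end{defn}

Let $\Conf_{a,b}(\Sigma)$ be the space of $a$ blue and $b$ red distinct points, where $a+b=n$. We write $\cL_{a,b}$ for the pullback of $\cL$ to this space, tensored with the sign character of the red points.

\subsection{Cutting along arcs}

Choose $\beta$ disjoint properly embedded arcs in $\Sigma$ whose complement is homeomorphic to $\C$. We use the standard stratification of configuration spaces by the number of points on these arcs.

\begin{lem}\label{lem:cut}
Let $\cL$ be a local system on $\Conf_n(\Sigma)$.
\begin{enumerate}
\item The total dimension of $H_c^*(\Conf_n(\Sigma);\cL)$ is at most $(n+1)2^{n+\beta}\rk\cL$.
\item If $\cL$ has type $\zeta$ and $H_c^{n+d}(\Conf_{a,b}(\Sigma);\cL_{a,b})\ne0$, then $H^d_{a',b'}\ne0$ for some $a'\le a$ and $b'\le b$.
\end{enumerate}
\end{lem}

\begin{proof}
The stratum of $\Conf_n(\Sigma)$ with $j$ points on the arcs is a disjoint union of at most $2^{j+\beta}$ copies of $\Conf_{n-j}(\C)\times\R^j$. The Fox--Neuwirth decomposition \cite{FN} of $\Conf_{n-j}(\C)$ has at most $2^{n-j}$ cells. This proves (1).

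A component of the corresponding stratum of $\Conf_{a,b}(\Sigma)$ has the form $\Conf_{a',b'}(\C)\times\R^j$. On it, $\cL_{a,b}$ is a sum of copies of $\kappa\otimes\sgn_{b'}$. By Poincar\'e duality, its $H_c^{n+d}$ is a sum of copies of $H^d_{a',b'}$. This proves (2).
\end{proof}

\subsection{Adding a point at a puncture}

Fix $p\in\Sigma$ and put $\Sigma^\circ=\Sigma\setminus\{p\}$. Let
\[
s:\Conf_{n-1}(\Sigma^\circ)\to\Conf_n(\Sigma^\circ)
\]
be the map which pushes a configuration away from $p$ and adds a new point close to $p$.

\begin{prop}\label{prop:stab}
Let $\cL$ be a local system of type $\zeta$ on $\Conf_n(\Sigma)$. Then
\[
s_*:H_i(\Conf_{n-1}(\Sigma^\circ);s^*\cL)\to H_i(\Conf_n(\Sigma^\circ);\cL)
\]
is an isomorphism for $i\le n-3$.
\end{prop}

\begin{proof}
It suffices to show that the cone of $s$ has no homology in degrees $\le n-2$. Suppose that $s$ is modelled by the inclusion of an open subset of $\Conf_n(\Sigma^\circ)$ with complement $\Xi_n$. By duality, the required statement is
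\begin{equation}\label{eq:xi}
H_c^{n+d}(\Xi_n;\cL)=0\qquad\text{for }d\ge2.
\end{equation}
It does not depend on the choice of model.

\textit{Case 1: $\Sigma$ is a plane.} Here $\cL$ is a sum of copies of $\kappa$, so we may assume it has rank one. Identify $\Sigma^\circ$ with $\C^\times$ in such a way that $p=\infty$. For each $m$, let $\cL_m$ be the rank-one local system on $\Conf_m(\C^\times)$ on which half twists act by $-\zeta$, and the loop of the innermost point around $0$ acts by $\zeta^{2-2n}$. A small loop around $p$ acts trivially on $\cL$, so the restriction of $\cL$ is $\cL_n$.

We use Hoang's description of the Fox--Neuwirth complex of the punctured plane (\cite{Hoa22}; see also \cite[\S4]{Hoa23}). The cells record the vertical columns of a configuration. A cell with $d$ columns other than the one through $0$ has dimension $m+d$. The Borel--Moore chain complex with coefficients in $\cL_m^\vee$ is the degree-$m$ part of the two-sided bar complex computing
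\[
\C\otimes^L_\Gamma\mathfrak{M}\otimes^L_\Gamma\C.
\]
Here $\Gamma$ is the algebra \eqref{eq:gamma}. The graded bimodule $\mathfrak{M}$ accounts for the column through $0$, and it is free as a left $\Gamma$-module. Thus, with $M=\C\otimes_\Gamma\mathfrak{M}$, the group $H_c^{m+d}(\Conf_m(\C^\times);\cL_m)$ is dual to $\Tor_d^\Gamma(M,\C)_m$.

Model $s$ by the open set of configurations whose rightmost column is a single point to the right of $0$. The chains on $\Xi_n$ are spanned by the bar words which do not end in the letter $x$. They form the kernel of the surjective chain map which deletes a final $x$. This chain map induces the connecting homomorphism of the extension $0\to\C x\to\C[x]/(x^2)\to\C\to0$, where $z$ acts by zero. Hence $H_c^{n+d}(\Xi_n;\cL)$ is dual to $\Tor^\Gamma_d(M,\C[x]/(x^2))_n$.

Rotation of $\C^\times$ gives a central element of $\pi_1\Conf_{n-j}(\C^\times)$, which acts on $\cL_{n-j}$ by $\zeta^{j(j-1)-n(n-1)}$. Unless this scalar is $1$, we have $\Tor_*^\Gamma(M,\C)_{n-j}=0$. If $N\nmid n(n-1)$, this applies to $j=0$ and $j=1$, and \eqref{eq:xi} follows. If $N\mid n(n-1)$, it applies to $2\le j\le N-1$, and so
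\[
\Tor_d^\Gamma(M,\C[x]/(x^2))_n\cong\Tor_d^\Gamma(M,\C[x]/(x^N))_n.
\]
The right side vanishes for $d\ge2$, because $\C[x]/(x^N)=\Gamma/(z)$ has projective dimension $1$.

\textit{Case 2: general $\Sigma$.} Choose a closed disc $\Delta\subset\Sigma$, disjoint from the arcs, with $p$ on its boundary. Model $s$ by the open set of configurations with one point in the interior of $\Delta$ and all others outside $\Delta$. Stratify its complement $\Xi_n$ by the number $j$ of points on the arcs. Each stratum is a disjoint union of copies of $\Xi'_{n-j}\times\R^j$. Here $\Xi'_m$ is the corresponding space for the plane obtained by deleting the arcs, and $\Xi'_0$ is a point. By Case 1, $H_c^{n+d}$ vanishes on every stratum for $d\ge2$.
\end{proof}

\section{Sums over prime divisors}\label{sec:primes}

In this section we prove Theorem~\ref{thm:compare}, and we keep its notation. Implied constants are $\rk\cL$ times a quantity depending only on $U$ and $N$. The letters $D$, $E$ and $F$ denote reduced effective divisors on $U$, with $\deg D=n$. Put
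\[
A_E:=\sum_{D\ge E}f(D),\qquad A:=A_0,\qquad T_b:=\sum_{\deg E=b}\mu(E)A_E.
\]
Define $A^\mu_E$ and $A^\mu$ in the same way, with $\mu f$ in place of $f$.

\subsection{Passage to characteristic zero}

Lift the smooth compactification of $U$ to the Witt ring $W=W(\F_q)$, and lift each closed point to a finite \'etale $W$-subscheme. This lifts $U$ and all its open subsets. Fix an embedding $W\subset\C$.

The ordered configuration spaces of these lifts have smooth compactifications whose boundary is a relative normal crossings divisor \cite{FM}. By the specialization theorems for tame covers and their cohomology (\cite[Exp.~XIII]{SGA1} and \cite[Th.~finitude, Appendice]{SGA45}), the sheaf $\cL$ extends uniquely over $W$. By the same theorems, its cohomology on these spaces, with or without supports, is lisse on $\mathrm{Spec}\,W$ and commutes with base change. Taking isotypic parts for symmetric groups gives the same statement for unordered and coloured configurations. By Abhyankar's lemma, a half twist acts on the complex fibre of $\cL$ by a root of unity of order $\mathrm{lcm}(2,N)$. So this local system has type $\zeta$ for some primitive $N$th root of unity $\zeta$.

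We will combine these facts with the Grothendieck--Lefschetz trace formula. By Deligne \cite{Del}, the Frobenius eigenvalues on $H_c^k$ of a lisse sheaf with finite monodromy have absolute value at most $q^{k/2}$.

\subsection{Sums of type II}

\begin{prop}\label{prop:II}
We have $A,A^\mu\ll n2^nq^{(1/2+1/N)n}$. Moreover,
\[
T_b\ll n4^nq^{(1/2+1/N-2\delta)n}
\]
if $\min(b,n-b)\ge n/N$, or if $N$ is odd and $b\ge n/N$.
\end{prop}

\begin{proof}
Let $a=n-b$. The trace function of $\cL_{a,b}$ at $(F,E)$ is $(-1)^b\mu(E)f(F+E)$, and its sum is $(-1)^bT_b$. Apply Lemma~\ref{lem:cut}(1) to the pushforward of $\cL_{a,b}$ to $\Conf_n$. It shows that the total Betti number is $\ll n2^n\binom nb$.

Suppose that $H_c^{n+d}\ne0$. Lemmas~\ref{lem:cut}(2) and~\ref{lem:line} give $d\le2n/N+1$, which bounds $A=T_0$ and $A^\mu=T_n$. The bound in Theorem~\ref{thm:vanishing} increases with $a$ and with $b$, so it also applies to $d$. In the stated ranges it gives
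\[
\frac d2\le\frac nN\cdot\frac{9N^2-3}{9N^2-1}+4\le\frac nN-2\delta n+4.\qedhere
\]
\end{proof}

\subsection{Sums of type I}

Let $w(E):=\prod_{\fp\le E}(q^{\deg\fp}+1)^{-1}$. This is the proportion of square-free divisors which contain $E$.

\begin{prop}\label{prop:I}
If $\deg E=b\le n$, then $A_E=w(E)A+O(n^24^nq^{(n-b)/2})$.
\end{prop}

\begin{proof}
Write $E=E'+\fp$ with $\fp$ prime of degree $k$. Put $m=n-\deg E'$ and $U'=U\setminus E'$. Let $\mathcal{G}$ be the pullback of $\cL^\vee$ to $Y=\Conf_m(U')$ under addition of $E'$. Consider the open and closed subschemes
\[
j:Y^\circ=\Conf_m(U\setminus E)\to Y,\qquad i:Y^\fp=\Conf_{m-k}(U\setminus E)\to Y,
\]
where $i$ adds $\fp$. The sums of $f$ over their rational points are $A_{E'}-A_E$ and $A_E$ respectively.

We first construct a morphism $Rj_*j^*\mathcal{G}\to i_*i^*\mathcal{G}$ over $W$. Let $\mathrm{Spec}\,W'$ be the lift of $\fp$. Choose an affine neighbourhood $U_1$ of the tautological section of $U'_{W'}$ which avoids the conjugate sections, and an \'etale function $t$ on $U_1$ vanishing exactly on that section. Write $\mathsf{R}$ for Weil restriction from $W'$ to $W$. Let $Y_1\subset\mathsf{R}U_1\times Y^\fp$ be the open set on which all $m$ points are distinct.

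The map $Y_1\to Y$ is \'etale, and $t$ induces a smooth map $Y_1\to\mathsf{R}\mathbb{A}^1$. Its fibre over $0$ is $Y^\fp$, and the preimage of the torus $\mathsf{R}\mathbb{G}_m$ is the preimage of $Y^\circ$. By smooth base change, $i^*Rj_*j^*\mathcal{G}$ is the tensor product of $i^*\mathcal{G}$ with the cohomology complex of this torus over $W$. Restriction to the identity section of the torus gives the required morphism.

On the special fibre we obtain Frobenius-equivariant maps
\begin{equation}\label{eq:sp}
H^\nu(Y^\circ_{\overline{\F}_q};\mathcal{G})\to H^\nu(Y^\fp_{\overline{\F}_q};\mathcal{G}).
\end{equation}
On the complex fibre, $\fp$ splits into points $p_1,\dots,p_k$. There the map is induced by adding one point near each $p_l$, at a small positive value of $t$. This is a composite of $k$ maps $s$. For the $l$th of these, the surface is $(U\setminus E)(\C)\cup\{p_l\}$, and the local system is obtained from $\cL$ by adding the fixed points $E'+p_{l+1}+\dots+p_k$. Proposition~\ref{prop:stab} applies to each of them, so \eqref{eq:sp} is an isomorphism for $\nu\le m-k-2$.

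By Poincar\'e duality, $q^{-m}(A_{E'}-A_E)$ and $q^{k-m}A_E$ are the alternating traces of inverse Frobenius on the two sides of \eqref{eq:sp}. Its eigenvalues on $H^\nu$ have absolute value at most $q^{-\nu/2}$. The total Betti numbers are $\ll n2^{m+b}\le n4^n$ by Lemma~\ref{lem:cut}(1). Hence
\[
q^{-m}(A_{E'}-A_E)-q^{k-m}A_E\ll n4^nq^{-(m-k)/2}.
\]
Since $m-k=n-b$, this says that
\[
A_E=\frac{A_{E'}}{q^k+1}+O\big(n4^nq^{(n-b)/2}\big).
\]
The proposition follows by induction on the number of primes in $E$, which is at most $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
The sum $\sum_{E\le D}\mu(E)\deg E$ equals $-n$ if $D$ is prime, and $0$ otherwise. So
\begin{equation}\label{eq:sieve}
n\sum_{\deg\fp=n}f(\fp)=-\sum_{b=0}^nbT_b.
\end{equation}
Since $q^\delta>4$, any term of size $n^{O(1)}4^nq^{(1/2+1/N-2\delta)n}$ is absorbed by the error term of the theorem. We call such terms negligible.

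Define
\[
\Phi(u)=\sum_{b\ge0}c_bu^b:=\sum_E\mu(E)w(E)u^{\deg E}=\prod_\fp\Big(1-\frac{u^{\deg\fp}}{q^{\deg\fp}+1}\Big).
\]
The Euler product for $\Phi(u)Z_U(u/q)$ converges absolutely for $|u|<q$, and its value at $u=1$ is $Z_U(q^{-2})$. By the Riemann hypothesis for curves, $\Phi$ is holomorphic for $|u|<q^{1/2}$. Thus
\[
c_b\ll q^{-b/3},\qquad\Phi(1)=0,\qquad\Phi'(1)=-C_U.
\]

There are $O(q^b)$ divisors $E$ of degree $b$. So Proposition~\ref{prop:I} gives
\[
T_b=c_bA+O\big(n^24^nq^{(n+b)/2}\big),
\]
and the error is negligible for $b<n/N$. By Proposition~\ref{prop:II}, $A\sum_{b\ge n/N}bc_b$ is negligible as well. Hence the range $b<n/N$ contributes $-\Phi'(1)A=C_UA$ to \eqref{eq:sieve}, up to negligible terms.

If $N$ is odd, all remaining $T_b$ are negligible by Proposition~\ref{prop:II}. This includes $T_n=A^\mu$, so the proof is complete in this case.

If $N$ is even, only the terms with $a=n-b<n/N$ remain. Now $4\mid N$, so $\cL\otimes\sgn$ is also admissible, and its trace function is $(-1)^n\mu f$. Since $T_{n-a}=\sum_{\deg F=a}\mu(F)A^\mu_F$, the same argument shows that these terms contribute
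\[
-\sum_{a\ge0}(n-a)c_aA^\mu=\big(\Phi'(1)-n\Phi(1)\big)A^\mu=-C_UA^\mu,
\]
up to negligible terms.
\end{proof}

\section{Gauss sums}\label{sec:gauss}

In this last section we realize Gauss sums as trace functions and deduce Theorem~\ref{thm:main}. We return to the notation of that theorem.

If $c$ is not square-free, then $g_\chi(c)=0$. Suppose that $c$ is square-free of degree $n$, and put $c'=dc/\omega$. By the residue theorem, the argument of $\psi$ in the definition of $g_\chi(c)$ is the trace of $-d/c'$ from $\cO/c$ to $\F_q$. The Hasse--Davenport relation then gives the well-known formula
\begin{equation}\label{eq:HD}
g_\chi(c)=(-G_\chi)^n\mu(c)\,\chi(\Nm_c(-c')),\qquad G_\chi:=\sum_{x\in\F_q^\times}\chi(x)\psi(x).
\end{equation}
For $D\in\Conf_n(U)(\F_q)$, put
\[
f(D):=\sum_c\Psi(c)\,g_\chi(c)\,|c|^{-1/2},
\]
where $c$ runs over the generators of the ideal of $D$ modulo $\cO^{\times o}$.

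\begin{lem}\label{lem:sheaf}
Let $n\ge2$. If $o=N$, then $f$ is a linear combination of trace functions of admissible sheaves. The number of terms, the coefficients and the ranks are bounded independently of $n$. If $o=2N$ with $N$ odd, the same is true of $\mu f$.
\end{lem}

\begin{proof}
Choose a uniformizer at each $v\in S$, and let $c_v\in\F_v^\times$ be the leading coefficient of $c$ at $v$. By linearity, we may assume that $\Psi$ is supported where $v(c)\equiv t_v\pmod o$ for all $v\in S$, and that it equals $\prod_v\chi(\Nm_{\F_v/\F_q}c_v)^{e_v}$ there. Here $t_v$ and $e_v$ are fixed integers. Put $T=\sum t_vv$.

Let $X$ be the stack of triples $(D,L,\alpha)$, where $D\in\Sym^nU$, $L$ is a line bundle on the complete curve, and $\alpha:L^{\otimes o}\cong\cO(D+T)$. If $X$ is empty, then $f=0$. Otherwise $X$ is a $\mu_o$-gerbe over a finite \'etale cover of $\Sym^nU$. This cover is a torsor under the $o$-torsion of the Jacobian.

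Given an $\F_q$-point of $X$, choose a basis of $L|_U$ and write the image of its $o$th power under $\alpha$ as $1/c$. This identifies the $\F_q$-points over $D$ with the generators $c$ of $D$, modulo $\cO^{\times o}$, such that $v(c)\equiv t_v\pmod o$ for all $v\in S$. Each point has $o$ automorphisms.

Differentiation and division by $\omega$ give a map $L^{\otimes-o}|_D\cong\cO(-D)|_D\to\cO_D$. Its norm is a section of the $o$th power of a line bundle on $X$. The section vanishes exactly along the discriminant, and to order one there, as one sees from $c=t^2-u$. Away from the discriminant, its $o$th roots form a $\mu_o$-torsor whose class at $c$ is $\Nm_c(c')$. Similarly, for $v\in S$, the uniformizer trivializes the $o$th power of the norm of $L|_v$. This gives a $\mu_o$-torsor on all of $X$ with class $(\Nm_{\F_v/\F_q}c_v)^{\pm1}$.

So over $\Conf_n(U)$, the stack $X$ carries a rank-one sheaf with trace function $\Psi(c)\chi(\Nm_cc')$. Push it forward to $\Conf_n(U)$ and tensor with the sign character. The result is lisse, of rank at most $o^{2g}$, where $g$ is the genus of $K$. By \eqref{eq:HD}, its trace function is $f/o$ times a constant of absolute value $1$.

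This sheaf has finite monodromy. It is geometrically trivialized by a tower of abelian covers of exponent dividing $2o$, so its geometric monodromy group has order prime to $q$. Inertia along the discriminant acts by the product of a character of order $o$ and the character of order $2$. If $o=N$, this product has order $\mathrm{lcm}(2,N)$. If $o=2N$, a further twist by the sign makes the sheaf admissible.
\end{proof}

Replacing $f$ by $\mu f$ changes the sign of both sums in Theorem~\ref{thm:compare}. So in either case of Lemma~\ref{lem:sheaf},
\begin{equation}\label{eq:reduce}
n\sum_{\deg\fp=n}f(\fp)=C_U(A-A^\mu)+O\big(q^{(1/2+1/N-\delta)n}\big).
\end{equation}
It remains to evaluate the square-free sums $A$ and $A^\mu$. This is done by Kubota's theory of metaplectic Eisenstein series, which Kazhdan and Patterson developed over all global fields. We need only the following qualitative statement.

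\begin{thm}[{\cite[Ch.~II]{KP}}]\label{thm:KP}
Let $\xi$ be a character of $\F_q^\times$ of order $m\ge3$, where $m\mid o$. Let $\Theta$ be a function on $K_S^\times/K_S^{\times o}$. The series
\[
\sum_{c\bmod\cO^{\times o}}\Theta(c)\,g_\xi(c)\,|c|^{-s}
\]
continues meromorphically to $\mathrm{Re}\,s>1$. It is holomorphic there, apart from at most simple poles at the points where $q^{o(s-1-1/m)}=1$.
\end{thm}

By Cauchy's formula, the residues determine a function $\tau_{\xi,\Theta}$ on $\mathbb{Z}/o$ such that, for every $\varepsilon>0$,
\begin{equation}\label{eq:kubota}
\sum_{\deg c=n}\Theta(c)\frac{g_\xi(c)}{|c|^{1/2}}=\tau_{\xi,\Theta}(n)\,q^{(1/2+1/m)n}+O\big(q^{(1/2+\varepsilon)n}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sum $A$ is given by \eqref{eq:kubota} with $(\xi,\Theta)=(\chi,\Psi)$. If $o=N$, we set $\tau=\tau_{\chi,\Psi}$. If $o=2N$, then $A$ is absorbed by the error term, and we set $\tau=0$.

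If $o$ is odd, then $A^\mu$ is absorbed by the error term by Proposition~\ref{prop:II}. We set $\tau'=0$ and $\theta=1$.

Suppose that $o$ is even, and let $\rho$ be the quadratic character of $\F_q^\times$. Then $\chi\rho$ has order $N$. By Weil's product formula \cite{Weil}, there is a function $\eta$ on $K_S^\times/K_S^{\times2}$, of absolute value $1$, such that $g_\rho(c)=\eta(c)|c|^{1/2}$ for square-free $c$. Applying \eqref{eq:HD} to $\chi$, $\rho$ and $\chi\rho$, we find
\[
\mu(c)g_\chi(c)=\theta^{\deg c}\,\eta(c)^{-1}g_{\chi\rho}(c),\qquad\theta:=-\frac{G_\chi G_\rho}{\sqrt q\,G_{\chi\rho}}.
\]
So $A^\mu$ is $\theta^n$ times the sum \eqref{eq:kubota} with $(\xi,\Theta)=(\chi\rho,\Psi/\eta)$. We set $\tau'=\tau_{\chi\rho,\Psi/\eta}$. Substituting into \eqref{eq:reduce} completes the proof.
\end{proof}

We close with two remarks. First, for nonzero $r\in\cO$, the twisted Gauss sum $g_\chi(r,\pi)$ is defined by replacing $\omega$ with $r\omega$. Add the primes dividing $r$ to $S$, so that $r\omega$ becomes a generator of the module of differentials. Then multiply $\Psi$ by the indicator function of the condition that $v(c)\equiv0\pmod o$ at the new places. By \eqref{eq:HD}, Theorem~\ref{thm:main} for these data is the asymptotic formula for $g_\chi(r,\pi)$.

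Second, the functions $\tau$ and $\tau'$ are combinations of Fourier coefficients of the theta series on the $N$-fold cover of $\mathrm{GL}_2$ over $K$. They vanish for some $\Psi$ and some classes of $n$, and we do not evaluate them. The theta representation has a nonzero Whittaker coefficient \cite[Ch.~II]{KP}. Hence for odd $N$ and every $K$ as in Theorem~\ref{thm:main}, there are $S$, $\omega$ and $\Psi$ for which the main term is not identically zero.

\end{document}
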